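\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Decay estimates for a three-dimensional magnetic operator]
{Decay estimates for a three-dimensional magnetic Schr\"odinger operator: the exponent $3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of exponential decay of the low-energy states of $H^h=(-ih\nabla-\vec A)^2$ in $\RR^3$. The magnetic field is analytic, its lines can be straightened, and it has one non-degenerate well or a periodic array of them. Matching upper and lower estimates show that a length $\ell$ along the field line of the well costs $\ell h^{-1/2}$ in the exponent, while a distance $\delta$ across it costs $\delta^2h^{-1}$. For a small periodic modulation of a uniform field of almost any direction, the two costs balance in a new law: the typical value of the density is $\exp(-h^{-3/4+o(1)})$. The lowest spectral bands are at most this wide, and for the ground band this width is attained after an exponentially small periodic perturbation.
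\end{abstract}

\maketitle

\section{Preliminaries and main results}

\subsection{Main assumptions}
Our subject is the behavior, away from the magnetic wells and as $h\to0$, of the low-energy states of
\[
H^h=\sum_{j=1}^3\left(hD_{X_j}-A_j(X)\right)^2\quad\text{in }L^2(\RR^3).
\]
The field $\vec B=\operatorname{rot}\vec A$ is periodic under a discrete subgroup $\Gamma\subset\RR^3$. The main cases are $\Gamma=\{0\}$ and $\Gamma$ a lattice. We write $\Phi^t$ for the flow of $\vec B$. The letters $c,C$ denote positive constants independent of $h$.

We make two assumptions throughout. First, there is one well $X_0$ modulo $\Gamma$, and it is non-degenerate:
\begin{equation}\label{ass1}
b_0:=|\vec B(X_0)|>0,\qquad |\vec B(X)|-b_0\ge c\min\big(1,\dist(X,X_0+\Gamma)\big)^2 .
\end{equation}
Second, there are a constant vector $\vec B_0$ and a diffeomorphism $\Theta$ of $\RR^3$ such that
\begin{equation}\label{ass2}
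\vec B\circ\Theta=D\Theta\,\vec B_0,\qquad \det D\Theta=1,
\end{equation}
where $\Theta-\mathrm{id}$ is $\Gamma$-periodic and has a bounded holomorphic extension to a strip $\{|\Im Z|<r_0\}$.

The second assumption holds for the following divergence-free fields $\vec B=\vec B_0+\vec B_1$, with $\vec B_1$ holomorphic in a strip (see Section~\ref{s:examples}).
\begin{itemize}
\item[(a)] \emph{Magnetic mirrors:} $\vec B\cdot\vec B_0\ge c$ on $\RR^3$, and $|\vec B_1(Z)|\le C(1+|\Re Z\cdot\vec B_0|)^{-2}$.
\item[(b)] \emph{Modulated uniform fields:} $\Gamma$ is a lattice, $\vec B_0$ is Diophantine, and $\vec B_1$ is any periodic field of mean zero which is small enough in the strip.
\end{itemize}
Here $\vec B_0$ is called Diophantine if its exponent
\[
\tau=\inf\Big\{\sigma:\ \inf_{m\in\Gamma^*\setminus\{0\}}|m|^\sigma|m\cdot\vec B_0|>0\Big\},\qquad \Gamma^*=\{m: m\cdot\Gamma\subset2\pi\mathbb Z\},
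\]
is finite. One always has $\tau\ge2$, and $\tau=2$ for almost every direction of $\vec B_0$.

\subsection{Main statements}
Fix $K>0$. Let $I\subset(-\infty,hb_0+Kh^{3/2}]$ be any Borel set, which may depend on $h$, such that $\Pi=1_I(H^h)\ne0$. We study the normalized density
\[
\rho_h(X)=\Pi(X,X)\big/\sup_{X'}\Pi(X',X').
\]
If $\Pi$ projects on a single eigenfunction $\psi$, then $\rho_h=|\psi|^2/\sup|\psi|^2$. The role of the Agmon distance is played by
\[
D_h(X)=\inf_{t\in\RR,\ \gamma\in\Gamma}\left(\frac{|t|}{h^{1/2}}+\frac{|X-\gamma-\Phi^t(X_0)|^2}{h}\right).
\]

\begin{thm}\label{t:main}
There are $c,C,h_0>0$, depending only on $\vec B$ and $K$, such that the following holds for $h\in(0,h_0]$ and $X\in\RR^3$.
\begin{enumerate}
\item $\log(1/\rho_h(X))\ge c\min(D_h(X),h^{-1})-Ch^{-1/2}$.
\item If $D_h(X)+h^{-1/2}\le\Lambda\le ch^{-1}$, then the mean value of $\log(1/\rho_h)$ over the ball of center $X$ and radius $(h\Lambda)^{1/2}$ is at most $C\Lambda$.
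\end{enumerate}
\end{thm}

For a single well, the eigenfunctions therefore decay at the rate $h^{-1/2}$ along one field line and at the rate $h^{-1}$ off it. In the periodic case this line is typically dense modulo $\Gamma$. A piece of length $\ell$ comes within about $\ell^{-1/2}$ of a typical point, and the cost $\ell h^{-1/2}+\ell^{-1}h^{-1}$ is smallest for $\ell=h^{-1/4}$. This leads to the next theorem.

\begin{thm}\label{t:34}
Let $\Gamma$ be a lattice and $\tau<\infty$. Let $\mathcal L(h)$ be the mean value of $\log(1/\rho_h)$ over $\RR^3/\Gamma$. Then $\mathcal L(h)\ge ch^{-3/4}$ for small $h$, and
\[
\limsup_{h\to0}\frac{\log\mathcal L(h)}{\log(1/h)}=\frac{\tau+1}{\tau+2}.
\]
If $\tau=2$, then for every $\epsilon>0$,
\[
\exp(-h^{-3/4-\epsilon})\le\rho_h(X)\le\exp(-h^{-3/4+\epsilon})
\]
outside a subset of $\RR^3/\Gamma$ whose measure tends to $0$ with $h$.
\end{thm}

To state the consequences for the spectrum, we recall \cite[Theorem~1.3]{HKRV} and its corollary. Consider a smooth field on $\RR^3$, bounded with all its derivatives, whose modulus has a unique, positive, non-degenerate minimum $b_0$ and lower limit at infinity greater than $b_0$. For each $m\ge0$, the $m$-th eigenvalue, counted with multiplicity, is
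\begin{equation}\label{e:HKRV}
\lambda_m(h)=\mu_m(h)+\mathcal O(h^{5/2}),\qquad \mu_m(h)=hb_0+h^{3/2}a^{1/2}+h^2(\vartheta m+\zeta),
\end{equation}
where $a,\vartheta>0$ and $\zeta$ depend only on the field near the well. In the periodic case we call
\[
\Sigma_m(H^h)=\Sp(H^h)\cap\big[\mu_m(h)-\vartheta h^2/3,\ \mu_m(h)+\vartheta h^2/3\big]
\]
the $m$-th band. The flux is irrational, so this set need not be an interval.

\begin{thm}\label{t:bands}
Let $\Gamma$ be a lattice and $\tau=2$. For every $m\ge0$, every $\epsilon>0$ and all small $h$, the set $\Sigma_m(H^h)$ is non-empty and
\[
\operatorname{diam}\Sigma_m(H^h)\le\exp(-h^{-3/4+\epsilon}).
\]
\end{thm}

\begin{thm}\label{t:sharp}
Let $\Gamma$ be a lattice, $\tau=2$ and $k\ge1$. Let $w(h)$ be the supremum of
\[
\operatorname{diam}\Sigma_0\big((hD-\vec A-\vec\alpha)^2+W\big)
\]
over all smooth, real, $\Gamma$-periodic $\vec\alpha$ and $W$ of $C^k$ norm at most $\exp(-h^{-3/4})$. Then $w(h)=\exp(-h^{-3/4+o(1)})$.
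\end{thm}

\begin{remark}
In the setting of Theorem~\ref{t:34}, the field line of the well meets every non-empty open subset of $\RR^3/\Gamma$. By Theorem~\ref{t:main}(2), the integral of $\rho_h$ over such a set is at least $e^{-C/\sqrt h}$. So the classical Agmon rate is optimal for the mass, but the mass is carried by thin filaments.
\end{remark}

\begin{remark}
We do not prove a lower bound for the band width of the unperturbed operator. We expect the exponent $3/4$ for generic fields. In other settings, magnetic tunneling can cancel exactly \cite{FSW}.
\end{remark}

\subsection{History of the problem}
Helffer and Kordyukov \cite{HK13} constructed quasimodes for a non-degenerate three-dimensional well, obtained upper bounds for the eigenvalues, and applied them to spectral gaps. The lower bounds were proved by Helffer, Kordyukov, Raymond and V\~u Ng\d{o}c \cite{HKRV}. These results concern powers of $h$. At the exponential level, the basic tool is the Agmon estimate of Helffer and Mohamed \cite{HM}, whose rate is $h^{-1/2}$. It gives bands of width $\mathcal O(e^{-c/\sqrt h})$ \cite{HK08}.

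The closest earlier work is by Guedes Bonthonneau, Raymond and V\~u Ng\d{o}c \cite{GRV}. Using the FBI transform, they obtained the rate $h^{-1}$ for analytic wells in dimension two. Their hypotheses provide global Darboux coordinates, as \eqref{ass2} does here. Tunneling formulas in dimension two followed \cite{FMR,FGMR}. We know of no earlier three-dimensional counterpart, and of no earlier appearance of the arithmetic of field lines in a semiclassical decay exponent.

Several ingredients of our proofs come from elsewhere. Erd\H os \cite{Er} discovered that angular analyticity gives Gaussian decay; see also \cite{Na,CN}. We use this idea locally, around an arbitrary field line. The combination of Carleman estimates, holomorphic extension and subharmonicity follows Donnelly and Fefferman \cite{DF}. The proof of Theorem~\ref{t:sharp} is inspired by the non-magnetic lower bounds of Kirsch and Simon \cite{KS}.

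Section~\ref{s:nf} reduces $H^h$ to an operator with constant field and variable metric. Section~\ref{s:rot} introduces complex rotations. Theorem~\ref{t:main} is proved in Section~\ref{s:decay} and the other theorems in Section~\ref{s:per}. The appendix contains the facts from complex analysis that we use.

\section{Preliminaries for the proof: Normal form}\label{s:nf}

\subsection{The two examples}\label{s:examples}
In case (a), $X\cdot\vec B_0$ grows at least linearly along each field line. Hence $\vec B_1$ and $D\vec B_1$ are uniformly integrable along these lines and along nearby complex paths. By Gronwall's lemma, $\Phi^t$ is holomorphic in a thinner strip, with $D\Phi^t$ bounded uniformly in $t$. Since
\[
\partial_t\big[\Phi^t(Y-t\vec B_0)\big]=D\Phi^t(Y-t\vec B_0)\,\vec B_1(Y-t\vec B_0),
\]
the limit $\Theta(Y)=\lim_{t\to+\infty}\Phi^t(Y-t\vec B_0)$ exists, and $\Theta-\mathrm{id}$ is bounded. The map $\Theta$ satisfies \eqref{ass2}, and its inverse is $\lim_{t\to+\infty}(\Phi^{-t}+t\vec B_0)$.

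In case (b) we use the theorem of Arnold and Moser, as stated in \cite{Po}. If $\vec B_1$ is small enough, there are $v\in\RR^3$ and an analytic diffeomorphism $\Theta$, with $\Theta-\mathrm{id}$ periodic, such that $(\vec B+v)\circ\Theta=D\Theta\,\vec B_0$. We remove $v$ by an argument going back to Herman. The flow of $\vec B+v$ on $\RR^3/\Gamma$ is uniquely ergodic. It preserves both the Lebesgue measure and its image under $\Theta$, so $\det D\Theta=1$. Taking mean values now gives $v=0$.

Condition \eqref{ass1} holds on a non-empty open set of such $\vec B_1$. For example, take a small multiple of $\sum_jv_j\cos(m_j\cdot X)$, where $(m_j)$ is a basis of $\Gamma^*$ with no element parallel to $\vec B_0$, $v_j\cdot m_j=0$ and $v_j\cdot\vec B_0=1$.

\subsection{Change of variables}
Dividing $h$ and $\vec A$ by $b_0$, we may assume $b_0=1$. Let $Y_0=\Theta^{-1}(X_0)$, choose $O\in SO(3)$ with $Oe_3=\vec B(X_0)$, and put
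\[
\kappa(y)=\Theta\big(Y_0+D\Theta(Y_0)^{-1}Oy\big).
\]
This map is bi-Lipschitz and preserves volume. It satisfies $D\kappa(0)=O$ and $D\kappa\,e_3=\vec B\circ\kappa$, so the magnetic $2$-form becomes $dy_1\wedge dy_2$. After a change of gauge, $H^h$ becomes
\[
P=L\cdot G(y)L,\qquad L=hD_y-\ba(y),\qquad \ba(y)=\tfrac12(-y_2,y_1,0),
\]
with $G=(D\kappa^{T}D\kappa)^{-1}$. We have $[L_1,L_2]=ih$, and $L_3$ commutes with $L_1$ and $L_2$. The matrix $G$ is bounded and holomorphic in a strip, and uniformly positive on $\RR^3$.

We still write $\Gamma$ for the group of periods in the variable $y$. It is now also the set of wells, and $\tau$ is the exponent of $e_3$. Put
\[
r=(y_1^2+y_2^2)^{1/2},\quad s=y_3,\quad b=|\vec B|\circ\kappa,\quad d(y)=\min(1,\dist(y,\Gamma)).
\]
For a symmetric matrix $S$, let $\det'S=S_{11}S_{22}-S_{12}^2$. Then
\begin{gather}
\det G=1,\qquad b^2=(G^{-1})_{33}=\det{}'G,\label{e:b}\\
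b\ge1+c_0d^2,\qquad |G-\mathrm{Id}|+|\nabla b|\le Cd .\label{e:well}
\end{gather}
We also put
\[
\nu(y)=h^{-1/2}|s|+h^{-1}r^2,\qquad \Delta(y)=\min_{\gamma\in\Gamma}\nu(y-\gamma),
\]
and note that
\begin{equation}\label{e:nu}
\nu(y+z)\le2\nu(y)+2\nu(z),\qquad \operatorname{vol}\{\nu\le\Lambda\}\le2\pi h^{3/2}\Lambda^2 .
\end{equation}
Since $\Phi^t(X_0)=\kappa(te_3)$ and $h^{-1/2}|t|+h^{-1}(s-t)^2\ge h^{-1/2}|s|-\frac14$, we have
\[
c\,D_h\circ\kappa\le\Delta\le C(D_h\circ\kappa+1).
\]
As $\log(1/\rho_h)\ge0$, it suffices to prove Theorem~\ref{t:main} in the variable $y$, with $\Delta$ in place of $D_h$.

\subsection{A lower bound for quadratic forms}
Functions will take values in $\ell^2$, with norm $|\cdot|$ and scalar product $\langle\cdot,\cdot\rangle$, linear in the first variable. Put $Q_S(v)=\int\sum_{j,k}S_{jk}\langle L_kv,L_jv\rangle$.

\begin{lem}\label{l:form}
Let $S(y)$ be real symmetric on an open set, with $S\ge c$ and $|S|+|\nabla S|\le C$. For $v\in H^1$ with compact support in this set,
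\[
Q_S(v)\ge h\int(\det{}'S)^{1/2}|v|^2-Ch^{3/2}\|v\|^2 .
\]
\end{lem}

\begin{proof}
Let $Y_1,Y_2,Y_3$ be the columns of the lower triangular Cholesky factor of $S$, and let $Z_l=Y_l\cdot L$. Then $Q_S(v)=\sum_l\|Z_lv\|^2$, and
\[
i(Z_1^*Z_2-Z_2^*Z_1)=-h(\det{}'S)^{1/2}+hY\cdot L
\]
with $Y$ bounded. Expanding $\|(Z_1+iZ_2)v\|^2\ge0$ gives
\[
Q_S(v)\ge h\int(\det{}'S)^{1/2}|v|^2-Ch\|Lv\|\,\|v\|.
\]
Finally, $Ch\|Lv\|\,\|v\|\le h^{1/2}Q_S(v)+C'h^{3/2}\|v\|^2$.
\end{proof}

\subsection{The density as a vector-valued solution}
The diamagnetic inequality for the heat kernel gives $\Pi(y,y)\le Ch^{-3/2}$. Let $(\psi_n)$ be an orthonormal basis of $\operatorname{Ran}\Pi$, and put
\[
U(y)=\Big(\sup_{y'}\Pi(y',y')\Big)^{-1/2}\big(\psi_n(y)\big)_n\in\ell^2 .
\]
By elliptic regularity $U$ is smooth, and
\begin{equation}\label{e:U}
|U|^2=\rho_h,\qquad \sup|U|=1,\qquad PU=\cE U,\qquad \|\cE-h\|\le Ch^{3/2}.
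\end{equation}
Here $\cE$ is the constant Hermitian matrix with entries $(P\psi_n,\psi_m)$. Its spectrum lies in $\bar I\cap\Sp(P)$, so the last bound follows from Lemma~\ref{l:form}.

For $p\in\RR^3$, the magnetic translation
\[
\cT_pu(y)=e^{-i\ba(p)\cdot y/h}u(p+y)
\]
commutes with each $L_j$. For $p\in\Gamma$ it commutes with $P$, so $\rho_h$ is periodic. We write $U_p=\cT_pU$.

Suppose that $L\cdot G'LV=\cE V$ in the ball $B(q,\sqrt h)$, where $G'$ is a symmetric matrix with $\Re G'\ge c$, bounded together with its derivatives. A magnetic translation and a dilation by $\sqrt h$ give a uniformly elliptic equation in the unit ball. Interior estimates then yield
\begin{equation}\label{e:int}
|V(q)|+h^{-1/2}|LV(q)|\le Ch^{-3/4}\|V\|_{L^2(B(q,\sqrt h))}.
\end{equation}

\section{Preliminaries for the proof: Complex rotations}\label{s:rot}

We rotate $U$ by an imaginary angle around a field line. This does not change its values on the line, but it produces a solution of a nearby equation with Gaussian decay away from the line.

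\subsection{Holomorphic extension}

\begin{lem}\label{l:hol}
There is $r_1>0$ such that $U$ extends holomorphically to $\{|\Im y|<r_1\}$, and
\[
|U_p(z)|\le Ce^{C|z|^2/h},\qquad p\in\RR^3,\ z\in\CC^3,\ |z|<r_1 .
\]
\end{lem}

\begin{proof}
Let $R_0>0$ be small and fixed, let $\sqrt h\le R\le R_0$, and put $N=R^2/h\ge1$. On the unit ball of $\RR^5$ define
\[
\widetilde U(y,x,t)=e^{-iNx}\cosh\big(t(N\cE/h+N^2)^{1/2}\big)\,U_p(Ry).
\]
By \eqref{e:U}, $|\widetilde U|\le e^{2N}$ and
\[
\big[(D_y+\ba(y)D_x)\cdot G(p+Ry)(D_y+\ba(y)D_x)+D_x^2+D_t^2\big]\widetilde U=0 .
\]
This scalar operator is elliptic, with coefficients bounded and holomorphic in a fixed complex ball, uniformly in $p$ and $R$. By analytic regularity \cite{MN}, each bounded solution extends holomorphically to a complex ball of fixed radius $\varrho$, where it is bounded by $C$ times its supremum on the real unit ball. We apply this to $\langle\widetilde U,e\rangle$ for all unit vectors $e$, and obtain
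\[
|U_p(z)|\le Ce^{2R^2/h}\quad\text{for }|z|<\varrho R.
\]
It remains to choose $R=\max(\sqrt h,2|z|/\varrho)$.
\end{proof}

For real $p,q$ and complex $z$, the definition of $U_p$ gives
\begin{equation}\label{e:gauge}
|U_p(q+z)|=e^{-\ba(q)\cdot\Im z/h}\,|U_{p+q}(z)| .
\end{equation}

\subsection{Rotation by an imaginary angle}
Let $O_\theta$ be the rotation of angle $\theta$ around the $s$-axis. For small $\varepsilon>0$ and real $y$ with $r\le1$, put
\[
V_p(y)=U_p(O_{i\varepsilon}y),\qquad G_p(y)=O_{i\varepsilon}^{-1}\,G(p+O_{i\varepsilon}y)\,O_{i\varepsilon}=S+iT,
\]
with $S$ and $T$ real symmetric. Thus $G_p(y)=G(p+y)+\mathcal O(\varepsilon)$. We write $|T|$ for the Hilbert--Schmidt norm.

\begin{lem}\label{l:rot}
For $\varepsilon$ small enough, the following holds for every $p\in\RR^3$.
\begin{enumerate}
\item $L\cdot G_pLV_p=\cE V_p$ and $V_p(0)=U(p)$.
\item $|V_p(y)|\le Ce^{-\varepsilon r^2/(4h)}$.
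\item If $r\le d:=d(p+y)$, then $\det'(S-|T|^2\,\mathrm{Id})\ge(1+c_0d^2/2)^2$ at $y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The potential $\ba$ is invariant under rotations, so the equation holds with a real angle $\theta$ in place of $i\varepsilon$. Both sides are holomorphic in $\theta$ near $0$.

(2) Write $O_{i\varepsilon}y=q+iv$, where
\[
q=(y_1\cosh\varepsilon,\ y_2\cosh\varepsilon,\ s),\qquad v=(-y_2,y_1,0)\sinh\varepsilon .
\]
Then $\ba(q)\cdot v\ge\varepsilon r^2/2$ and $|v|\le2\varepsilon r$. By \eqref{e:gauge} and Lemma~\ref{l:hol},
\[
|V_p(y)|\le C\exp\big((-\varepsilon/2+C\varepsilon^2)r^2/h\big).
\]

(3) We have $|O_{i\varepsilon}y-y|\le C\varepsilon d$. The identity matrix commutes with $O_{i\varepsilon}$, so \eqref{e:well} gives $|G_p(y)-G(p+y)|\le C\varepsilon d$. Hence $|T|\le C\varepsilon d$. Conjugation by $O_{i\varepsilon}$ preserves $\det'$. By \eqref{e:b}, \eqref{e:well} and Taylor's formula,
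\[
\det{}'S-\det{}'T=\Re\det{}'G(p+O_{i\varepsilon}y)\ge b(p+y)^2-C\varepsilon d^2 .
\]
Therefore $\det'(S-|T|^2\,\mathrm{Id})\ge(1+c_0d^2)^2-C\varepsilon d^2$, which gives the claim.
\end{proof}

We fix $\varepsilon$ small enough for this lemma and for Lemma~\ref{l:carl} below.

\section{Decay estimates}\label{s:decay}

\subsection{An energy inequality}

\begin{lem}\label{l:energy}
There are $C_1,C_2$ such that
\begin{equation}\label{e:energy}
\int d(p+y)^2f^2|V_p|^2\le C_2h\int|\nabla f|^2|V_p|^2
\end{equation}
for every real Lipschitz $f$ with compact support in $\{y:\ d(p+y)\ge\max(r,C_1h^{1/4})\}$.
\end{lem}

\begin{proof}
Put $V=V_p$, $v=fV$ and $f_j=\partial_jf$. Pairing the equation with $f^2V$ gives
\[
\int\sum_{j,k}(G_p)_{jk}\langle L_kv+ihf_kV,\ L_jv-ihf_jV\rangle=\int\langle\cE v,v\rangle .
\]
The real part of the left-hand side is
\[
Q_S(v)-h^2\int(\nabla f\cdot S\nabla f)|V|^2-2h\int\sum_{j,k}T_{jk}f_j\Re\langle L_kv,V\rangle .
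\]
The last term is at most $\int(|T|^2|Lv|^2+h^2|\nabla f|^2|V|^2)$ in modulus. Hence
\[
Q_{S-|T|^2\mathrm{Id}}(v)\le(h+Ch^{3/2})\|v\|^2+Ch^2\int|\nabla f|^2|V|^2 .
\]
Lemmas~\ref{l:form} and \ref{l:rot}(3) now give
\[
\int\big(\tfrac12c_0d(p+y)^2-Ch^{1/2}\big)|v|^2\le Ch\int|\nabla f|^2|V|^2 ,
\]
and we take $C_1$ large.
\end{proof}

\subsection{Upper estimate for the density}
We prove Theorem~\ref{t:main}(1) at a point $p$. Put $\Lambda=\min(\Delta(p),h^{-1})$. Since $\rho_h\le1$, we may assume that $\Lambda\ge C_3h^{-1/2}$ with $C_3$ large. Let
\[
\delta=\tfrac14(h\Lambda)^{1/2}\in[C_1h^{1/4},\tfrac14],\qquad \ell=\tfrac14h^{1/2}\Lambda\ge2 .
\]
For each $\gamma\in\Gamma$, the point $\gamma-p$ satisfies $r^2\ge8\delta^2$ or $|s|\ge2\ell$. So on the tube $\{r\le\delta,\ |s|\le\ell\}$ we have
\[
d(p+y)\ge\delta,\qquad d(p+se_3)\le2d(p+y).
\]

Let $\chi$ be a cut-off function supported in this tube, equal to $1$ for $r\le\delta/2$ and $|s|\le\ell-1$, with $|\nabla\chi|\le C/\delta$. We use \eqref{e:energy} with
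\[
f=\chi e^{-\phi(s)},\qquad \phi(s)=(16C_2h)^{-1/2}\Big|\int_0^sd(p+te_3)\,dt\Big| .
\]
The term containing $\phi'$ is absorbed by the left-hand side, and we get
\[
\delta^2\int f^2|V_p|^2\le4C_2h\int|\nabla\chi|^2e^{-2\phi}|V_p|^2 .
\]
As $\Gamma$ is discrete, $\phi(s)\ge c|s|h^{-1/2}$ for $|s|\ge1$. On the support of $\nabla\chi$, either $r\ge\delta/2$ or $|s|\ge\ell/2$. By Lemma~\ref{l:rot}(2), the right-hand side is at most
\[
Ch\big(e^{-c\delta^2/h}+e^{-c\ell/\sqrt h}\big)\le Che^{-c'\Lambda}.
\]
Since $f\ge c$ on $B(0,\sqrt h)$, estimate \eqref{e:int} gives
\[
\rho_h(p)=|V_p(0)|^2\le Ch^{-1}e^{-c'\Lambda}\le e^{-c'\Lambda/2}.
\]
This proves part (1).

By part (1) and periodicity, there is a point $p_0$ with
\begin{equation}\label{e:p0}
|U(p_0)|\ge\tfrac12,\qquad \nu(p_0)\le Ch^{-1/2}.
\end{equation}

\subsection{A Carleman estimate along a field line}
For the lower estimate we use a weight whose slope lies between the decay rates of the first two Landau levels. Fix $p$, and write $G^s=G(p+se_3)$ and $b_s=b(p+se_3)$. Put
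\[
\sigma_s=\frac{(2b_s-1)^{1/2}}{b_s},\qquad w(s)=\sigma_s(G^s)^{-1}e_3,
\]
\[
\Psi(y)=\int_0^sw_3(t)\,dt+w_1(s)y_1+w_2(s)y_2 .
\]
By \eqref{e:b}, $1\le w_3\le C$. Moreover $\nabla\Psi=w(s)+\mathcal O(r)$. Let
\[
P_\pm=e^{\pm\Psi/\sqrt h}(L\cdot G_pL-\cE)e^{\mp\Psi/\sqrt h},
\]
\[
\mathcal N(v)^2=h^2\|v\|^2+h\sum_j\|L_jv\|^2+\sum_{j,k}\|L_jL_kv\|^2 .
\]

\begin{lem}\label{l:carl}
If $\varepsilon$, $\delta_0$ and $h$ are small enough, then $\mathcal N(v)\le C\|P_\pm v\|$ for all smooth $v$ with compact support in $\{r<\delta_0\}$, uniformly in $p$.
\end{lem}

\begin{proof}
Freeze the coefficients at a point $se_3$ of the axis. The resulting operator is
\begin{align*}
\mathcal M_s&=(L\pm i\sqrt h\,w(s))\cdot G^s(L\pm i\sqrt h\,w(s))-h\\
&=L\cdot G^sL-2hb_s\pm2i\sqrt h\,\sigma_sL_3 .
\end{align*}
The operators $L\cdot G^sL$ and $L_3$ commute. Completing the square and using \eqref{e:b}, we see that on the fiber $L_3=\sqrt h\,\xi$ the first one has eigenvalues $h((2n+1)b_s+\xi^2/b_s^2)$, $n\ge0$. So $\mathcal M_s$ is normal, with spectral values
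\[
h\big((2n-1)b_s+\xi^2/b_s^2\pm2i\sigma_s\xi\big).
\]
Their modulus is at least $ch(1+n+\xi^2)$. Together with the elliptic estimate for a constant field, this gives
\[
\mathcal N(v)\le C(\|L\cdot G^sLv\|+h\|v\|)\le C\|\mathcal M_sv\| .
\]

Take a partition of unity $\sum\chi_j(s)^2=1$, with $\chi_j$ supported within $h^{1/4}$ of $s_j=jh^{1/4}$ and $\chi_j^{(l)}=\mathcal O(h^{-l/4})$. By \eqref{e:U},
\[
\|(P_\pm-\mathcal M_{s_j})\chi_jv\|\le C(\varepsilon+\delta_0+h^{1/4})\,\mathcal N(\chi_jv),
\]
with $C$ independent of $\varepsilon$ and $\delta_0$. Hence $\mathcal N(\chi_jv)\le C\|P_\pm\chi_jv\|$. Since $[L_3,\chi_j]=\mathcal O(h^{3/4})$, summing the squares gives
\[
\mathcal N(v)^2\le C\|P_\pm v\|^2+Ch^{1/2}\mathcal N(v)^2 ,
\]
and the last term is absorbed.
\end{proof}

\begin{prop}\label{p:prop}
Suppose that $|U(p)|\ge1/2$ and $1+|t|\le c_1h^{-1/2}$, with $c_1$ small enough. Then there is $z\in\CC^3$ such that
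\[
|z|^2\le C(1+|t|)\sqrt h,\qquad |U_{p+te_3}(z)|\ge e^{-C(1+|t|)/\sqrt h}.
\]
\end{prop}

\begin{proof}
We treat $t\ge0$ using $P_+$. The case $t<0$ is symmetric and uses $P_-$. Decrease $\delta_0$ so that $\delta_0\le1/2$ and $|w_1y_1+w_2y_2|\le1/2$ for $r\le\delta_0$.

Let $\chi=\chi'(r)\chi''(s)$ be a product of two cut-off functions. The first equals $1$ for $r\le\delta_0/2$ and is supported in $r<\delta_0$. The second equals $1$ on $[-1,t+\sqrt h]$ and is supported in $[-2,t+2\sqrt h]$. We arrange that $\partial^\alpha\chi=\mathcal O(h^{-|\alpha|/2})$, and apply Lemma~\ref{l:carl} to $v=e^{\Psi/\sqrt h}\chi V_p$.

By \eqref{e:int}, $\mathcal N(v)\ge h\|v\|\ge ch^{7/4}$. On the other hand, $P_+v=e^{\Psi/\sqrt h}[L\cdot G_pL,\chi]V_p$ is supported in the union of three regions:
\begin{itemize}
\item $-2\le s\le-1$, where $\Psi\le-1/2$;
\item $r\ge\delta_0/2$, where $V_p=\mathcal O(e^{-c/h})$;
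\item $|s-t|\le2\sqrt h$.
\end{itemize}
Also $\Psi\le C(1+t)$ on the support of $\chi$. Bounding $LV_p$ by \eqref{e:int}, we obtain
\[
ch^{7/4}\le Ce^{-1/(2\sqrt h)}+e^{C(1+t)/\sqrt h}\Big(e^{-c/h}+\max_{r\le1,\ |s-t|\le3\sqrt h}|V_p|\Big).
\]
For $c_1$ small, the maximum is therefore at least $e^{-C(1+t)/\sqrt h}$. By Lemma~\ref{l:rot}(2), it is attained at a point $y$ with $r^2\le C(1+t)\sqrt h$. Put $z=O_{i\varepsilon}y-te_3$. Since $\ba(te_3)=0$, formula \eqref{e:gauge} gives $|U_{p+te_3}(z)|=|V_p(y)|$.
\end{proof}

\subsection{Lower estimate for the density}
We prove Theorem~\ref{t:main}(2) at a point $q$. Let $\Delta(q)+h^{-1/2}\le\Lambda\le c/h$, with $c$ small, and put $R=(h\Lambda)^{1/2}$. By periodicity we may assume $\nu(q)\le\Lambda$.

With $p_0$ as in \eqref{e:p0}, we have $\nu(q-p_0)\le C\Lambda$. Let $t$ be the third coordinate of $q-p_0$. Then
\[
1+|t|\le C\sqrt h\,\Lambda,\qquad |p_0+te_3-q|\le CR .
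\]
Take $z$ from Proposition~\ref{p:prop} and put $z_0=p_0+te_3-q+z$. By \eqref{e:gauge},
\[
|z_0|\le C_4R,\qquad |U_q(z_0)|\ge e^{-C\Lambda},
\]
for some $C_4\ge1$. By Lemma~\ref{l:hol}, for $C_5$ large, the function
\[
z\mapsto\log|U_q(C_4Rz)|-C_5\Lambda
\]
is plurisubharmonic and negative on the polydisc of radius $4$. Its value at $z_0/(C_4R)$ is at least $-C\Lambda$. By Lemma~\ref{l:psh}, its $L^1$ norm on $[-1,1]^3$ is at most $C\Lambda$. For real $y$ we have $|U_q(y)|^2=\rho_h(q+y)$, and part (2) follows. \qed

\section{Periodic case and spectral bands}\label{s:per}

In this section $\Gamma$ is a lattice and $\tau<\infty$. We put $\Lambda_h=\max\Delta+h^{-1/2}$.

\subsection{Recurrence of the field line}

\begin{lem}\label{l:dio}
Let $e(\sigma)=(\sigma+1)/(\sigma+2)$.
\begin{enumerate}
\item The measure of $\{\Delta\le\Lambda\}$ in $\RR^3/\Gamma$ is at most $2\pi h^{3/2}\Lambda^2$.
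\item If $\sigma>\tau$, then $\Lambda_h\le Ch^{-e(\sigma)}$.
\item If $0<\sigma<\tau$, then along a sequence $h\to0$ we have $\Delta\ge\frac12h^{-e(\sigma)}$ on at least half of $\RR^3/\Gamma$.
\item $\nu(\gamma)\ge c(h\Lambda_h)^{-3}$ for all $\gamma\in\Gamma\setminus\{0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{e:nu}.

(2) This is the usual estimate of the ergodization time. Let $\delta=h^{1/(2\sigma+4)}$ and $J=\operatorname{diag}(\delta,\delta,\delta^{-\sigma})$. Take a smooth $f\ge0$, supported in the unit ball, with integral $1$. Poisson's formula gives
\[
\sum_{\gamma\in\Gamma}f(J^{-1}(y-\gamma))=c\det J\sum_{m\in\Gamma^*}\hat f(Jm)e^{im\cdot y}.
\]
Fix $\sigma'\in(\tau,\sigma)$. For $m\ne0$ we have $|Jm|\ge\delta|m|$ and $|Jm|\ge c\delta^{-\sigma}|m|^{-\sigma'}$. Hence $|Jm|^{\sigma'+1}\ge c\delta^{\sigma'-\sigma}$. Since $\hat f$ decreases rapidly, $\sum_{m\ne0}|\hat f(Jm)|\to0$. So for small $h$ the left-hand side is positive for every $y$, and
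\[
\Delta(y)\le\delta^{-\sigma}h^{-1/2}+\delta^2h^{-1}=2h^{-e(\sigma)}.
\]

(3) There are infinitely many $m\in\Gamma^*$ with $|m_3|\le|m|^{-\sigma}$. Take $h=|m|^{-2\sigma-4}$. If $\nu(y)\le\frac12h^{-e(\sigma)}$, then $|s|\le\frac12|m|^\sigma$ and $r\le2^{-1/2}|m|^{-1}$, so $|m\cdot y|<\pi/2$. Thus $\Delta\ge\frac12h^{-e(\sigma)}$ wherever $\cos(m\cdot y)\le0$.

(4) Let $N$ be the integer part of $(\Lambda_h/\nu(\gamma))^{1/2}$. Then $\nu(n\gamma)\le\Lambda_h$ for $0\le n\le N$. By \eqref{e:nu}, the set $\{\nu\le4\Lambda_h\}$ covers $\RR^3/\Gamma$ at least $N+1$ times. Hence
\[
(\Lambda_h/\nu(\gamma))^{1/2}\le N+1\le Ch^{3/2}\Lambda_h^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:34}]
By part (2) of the lemma, $\Lambda_h=o(h^{-1})$. We apply Theorem~\ref{t:main}(2) with $\Lambda=\Lambda_h$ and average over the center of the ball. This gives $\mathcal L(h)\le C\Lambda_h\le Ch^{-e(\sigma)}$ for every $\sigma>\tau$.

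Theorem~\ref{t:main}(1) and part (1) of the lemma give $\mathcal L(h)\ge ch^{-3/4}$. With part (3) instead, we get $\mathcal L(h)\ge ch^{-e(\sigma)}$ along a sequence, for every $\sigma\in(0,\tau)$.

If $\tau=2$, the pointwise upper bound for $\rho_h$ follows from Theorem~\ref{t:main}(1) and part (1) of the lemma. The lower bound follows from the bound on $\mathcal L(h)$ and Markov's inequality.
\end{proof}

From now on $\tau=2$, so that $ch^{-3/4}\le\Lambda_h\le h^{-3/4-o(1)}$. We take $K>a^{1/2}$.

\subsection{Width of the bands}
We prove Theorem~\ref{t:bands}, for small $\epsilon$. Put
\[
\Lambda_*=h^{-3/4+\epsilon/2},\qquad \Omega_h=\{\nu<\Lambda_*/4\},
\]
and let $P_D$ be the Dirichlet realization of $P$ in the long thin domain $\Omega_h$. By Lemma~\ref{l:dio}(4), $\nu(\gamma)\ge\Lambda_*$ for $\gamma\ne0$. By \eqref{e:nu},
\begin{equation}\label{e:sep}
\nu(y-\gamma)>\Lambda_*/4\qquad\text{for }y\in\Omega_h,\ \gamma\ne0 .
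\end{equation}

\emph{Step 1: comparison with $P_D$.} Let $E\in\Sp(P)$ with $E<h+Kh^{3/2}$. Construct $U$ from $I=[E-\eta,E+\eta]$, with $\eta$ small. Then $|(P-E)U|\le\eta|U|$ pointwise.

Choose a cut-off function $\chi$ equal to $1$ on $\{\nu\le\Lambda_*/20\}$ and supported in $\{\nu\le\Lambda_*/5\}$, with derivatives polynomially bounded in $1/h$. Within distance $\sqrt h$ of the support of $\nabla\chi$ we have $\Delta\ge\Lambda_*/50$. Theorem~\ref{t:main}(1) and \eqref{e:int} give $\|[P,\chi]U\|\le e^{-c\Lambda_*}$. Moreover, \eqref{e:p0} and \eqref{e:int} give $\|\chi U\|\ge ch^{3/4}$. The constants do not depend on $\eta$. Applying the spectral theorem to the components of $\chi U$ and letting $\eta\to0$, we get
\begin{equation}\label{e:conc}
\dist(E,\Sp(P_D))\le e^{-c\Lambda_*}.
\end{equation}

\emph{Step 2: a one-well operator.} Let $\chi_0$ have small support and be equal to $1$ near $0$. Put $\vec A_0(X)=\frac12\chi_0(X)\,\vec B(X_0)\times X$. For a small fixed $\epsilon_1>0$, the field
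\[
\vec B+\epsilon_1\sum_{\gamma\ne0}(\operatorname{rot}\vec A_0)(\cdot-X_0-\gamma)
\]
equals $\vec B$ near $X_0$. Outside any neighborhood of $X_0$, its modulus is at least $b_0+c$. Hence \eqref{e:HKRV} applies to the corresponding operator $\widetilde H$.

By Agmon estimates \cite{HM}, the eigenfunction of $\widetilde H$ for $\lambda_m(h)$ is $\mathcal O(h^\infty)$ away from $X_0$. Cutting it off gives an $\mathcal O(h^\infty)$ quasimode of $P$. Thus $\Sigma_m\neq\emptyset$.

\emph{Step 3: counting eigenvalues of $P_D$.} Let $u$ be a normalized eigenfunction of $P_D$ with eigenvalue at most $h+Kh^{3/2}$. By \eqref{e:sep}, $d\ge h^{1/5}$ on $\Omega_h\cap\{|y|\ge h^{1/5}\}$. The proof of Lemma~\ref{l:energy} with $\varepsilon=0$ needs no restriction on $r$, and gives
\[
h^{2/5}\int f^2|u|^2\le Ch\int|\nabla f|^2|u|^2
\]
whenever $f$ vanishes for $|y|\le h^{1/5}$. We use any fixed number of nested cut-off functions varying between $|y|=h^{1/5}$ and $|y|=2h^{1/5}$. Each one gains a factor $Ch^{1/5}$. So $u=\mathcal O(h^\infty)$ in $L^2(|y|\ge2h^{1/5})$.

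The ball $|y|\le5h^{1/5}$ lies in $\Omega_h$. We cut $u$ off between the radii $3h^{1/5}$ and $4h^{1/5}$ and use \eqref{e:int}. In this way, orthonormal eigenfunctions of $P_D$ give almost orthonormal $\mathcal O(h^\infty)$ quasimodes of $\widetilde H$.

By \eqref{e:HKRV}, $P_D$ therefore has at most one eigenvalue within $\vartheta h^2/2$ of $\mu_m(h)$, and this eigenvalue is $\lambda_m(h)+\mathcal O(h^\infty)$. With \eqref{e:conc}, we obtain $\operatorname{diam}\Sigma_m\le2e^{-c\Lambda_*}$. \qed

\subsection{Sharpness of the exponent}
We prove Theorem~\ref{t:sharp}. The admissible perturbations move the low-lying spectrum by $\mathcal O(e^{-ch^{-3/4}})$, so the upper bound follows from Theorem~\ref{t:bands}.

For the lower bound, let $\Pi$ be the projection associated with $\Sigma_0$. We have just seen that $\Sigma_0\subset\lambda_0(h)+\mathcal O(h^\infty)$, so it is at distance at least $ch^2$ from the rest of the spectrum. For an operator $M$ on $\operatorname{Ran}\Pi$, put
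\[
[M]=\inf_{\lambda\in\CC}\|M-\lambda\|.
\]
This is a seminorm, and $2[M]=\operatorname{diam}\Sp(M)$ if $M$ is self-adjoint. Write $L_0=1$.

\begin{prop}\label{p:var}
Let $\omega\in(0,1]$. Suppose that $[\Pi gL_j\Pi]\le\omega\|g\|_{C^{k+1}}$ for $j=0,\dots,3$ and all smooth real periodic $g$. Then $\omega\ge e^{-C\Lambda_h}$.
\end{prop}

\begin{proof}
Call a quantity \emph{negligible} if it is bounded by $e^{C\Lambda_h}\omega^c$, uniformly in the points involved. Powers of $h$ do not affect this notion. We must show that $1$ is negligible.

\emph{Step 1: pointwise information.} Define
\[
F_j(y):\operatorname{Ran}\Pi\to\ell^2(\Gamma),\qquad F_j(y)f=\big((L_j\cT_\gamma f)(y)\big)_\gamma ,
\]
and put $M_j=F_0^*F_j$. Then $M_j$ is periodic and
\[
\Pi gL_j\Pi=\int_{\RR^3/\Gamma}g(y)M_j(y)\,dy .
\]
By interior elliptic estimates, the norms of $F_j$ and $\nabla M_j$ are polynomially bounded in $1/h$. Take for $g$ an approximate identity at the scale $\omega^{1/(k+5)}$. We find numbers $a_j(y)$ such that $M_j(y)-a_j(y)$ is negligible.

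\emph{Step 2: $F_0F_0^*-a_0$ is negligible.} If $M_0(y)$ is not invertible, then $a_0$ is negligible. So is $\|F_0F_0^*\|=\|M_0\|$, and the claim follows.

Suppose now that $M_0(y)$ is invertible. Let $\varphi$ be the normalized ground state of $\widetilde H$, cut off in a small ball. Its magnetic translates have disjoint supports and are $\mathcal O(h^\infty)$ quasimodes. Hence the map
\[
\mathcal W:\ell^2(\Gamma)\to\operatorname{Ran}\Pi,\qquad \mathcal Wx=\sum_\gamma x_\gamma\Pi\cT_{-\gamma}\varphi ,
\]
is an isometry up to $\mathcal O(h^\infty)$. Thus $F_0\mathcal W$ is bounded below. Its matrix entries are
\[
e^{i\ba(\gamma')\cdot\gamma/h}\,(\cT_{\gamma-\gamma'}\Pi\varphi)(y),
\]
so it belongs to a twisted group von Neumann algebra of $\Gamma$. This algebra is finite, and in a finite algebra an operator which is bounded below is invertible. Hence $F_0$ is bijective, and $F_0F_0^*$ is unitarily equivalent to $M_0$. This proves the claim.

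\emph{Step 3: consequences for $U$.} We have $c\le\sup\Pi(y,y)\le Ch^{-3/2}$; the lower bound holds because $\Pi(y,y)\ge|\Pi\varphi(y)|^2$. Fix $\gamma\ne0$. The matrix entries of $F_0F_0^*$ show that
\begin{equation}\label{e:orth}
\Pi(y,y)-a_0(y)\quad\text{and}\quad\langle U(y+\gamma),U(y)\rangle\quad\text{are negligible.}
\end{equation}
Next,
\[
a_0F_j-a_jF_0=(a_0-F_0F_0^*)F_j+F_0(M_j-a_j)
\]
is negligible. Its row of index $0$ shows that $a_0L_jU-a_jU$ is negligible. We take the exterior product with $U$ and use $U\wedge L_jU=-ih\,U\wedge\partial_jU$. This shows that $|U|^2\,|U\wedge\partial_jU|$ is negligible. By \eqref{e:int}, $|U\wedge\partial_jU|\le Ch^{-1/2}|U|$. Therefore $|U\wedge\partial_jU|^3$, and hence $U\wedge\partial_jU$, is negligible on $\RR^3$.

\emph{Step 4: the direction of $U$ is almost constant.} Put $R=(h\Lambda_h)^{1/2}$. By Theorem~\ref{t:main}(2), every ball of radius $R$ contains a point where $|U|\ge e^{-C\Lambda_h}$. Call such points good.

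Let $p,q$ be good, with $|p-q|\le3R$. Put
\[
u(t)=U_p(t(q-p)),\qquad f(t)=\langle u(t),u(0)\rangle .
\]
By Lemma~\ref{l:hol} and Cauchy's inequality, $|u|+|u'|\le e^{C\Lambda_h}$ for complex $|t|\le20$. The function $u\wedge u'$ is negligible for real $t$. By Lemma~\ref{l:one}(1), it is negligible for $|t|\le3$.

Since $f(0)\ge e^{-C\Lambda_h}$, Lemma~\ref{l:one}(2) gives a circle $|t|=\varrho\in[2,3]$ on which $|f|\ge e^{-C\Lambda_h}$. On this circle,
\[
|(u/f)'|=|u'f-uf'|\,|f|^{-2}\le|u\wedge u'|\,|f|^{-2}
\]
is negligible. Put $v=u(\varrho)/f(\varrho)$, so that $|v|\le e^{C\Lambda_h}$. Then $u-fv$ is negligible on the circle, and also inside it by the maximum principle. Hence $u(0)\wedge u(1)$ is negligible. Since $p$ and $q$ are good, so is the angle between the complex lines spanned by $U(p)$ and $U(q)$.

Finally, join a good point $y_0$ to $y_0+\gamma$ by a chain of at most $C/R$ good points, with steps at most $3R$. The angle between complex lines is a distance, so the angle between $U(y_0)$ and $U(y_0+\gamma)$ is negligible. By \eqref{e:orth}, its cosine is negligible too. Therefore $1$ is negligible.
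\end{proof}

We now finish the proof of Theorem~\ref{t:sharp}. We have $2gL_j=gL_j+L_jg+ih\partial_jg$. So Proposition~\ref{p:var} provides a real periodic $g$, with $\|g\|_{C^k}\le1$, such that $Q=g$ or $Q=gL_j+L_jg$ satisfies
\[
[\Pi Q\Pi]\ge\eta:=e^{-C\Lambda_h}.
\]
Accordingly, let
\[
P_t=P+tg\qquad\text{or}\qquad P_t=(L+tgG^{-1}e_j)\cdot G\,(L+tgG^{-1}e_j).
\]
In both cases $P_t=P+tQ+\mathcal O(t^2)$. We take $t=\pm\eta^2$. After increasing $C$ if necessary, these perturbations are admissible, because $\Lambda_h\ge ch^{-3/4}$.

The operator $Q$ is $P$-bounded, and the gap around $\Sigma_0$ is at least $ch^2$. By first order perturbation theory, $\Sigma_0(P_t)$ is the spectrum of a self-adjoint operator on $\operatorname{Ran}\Pi$ of the form
\[
\Pi P\Pi+t\,\Pi Q\Pi+\mathcal O(h^{-N}t^2),
\]
with $N$ fixed. Since $[\,\cdot\,]$ is a seminorm, one of the two signs of $t$ gives
\[
\operatorname{diam}\Sigma_0(P_t)\ge2\eta^3-Ch^{-N}\eta^4\ge\eta^3 .
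\]
As $\Lambda_h=h^{-3/4+o(1)}$, the theorem follows. \qed

\appendix
\section{Subharmonic functions}

\begin{lem}\label{l:psh}
Let $\phi\le0$ be plurisubharmonic on $\{z\in\CC^3:\max|z_j|<4\}$, and let $\max|z^0_j|\le1$. Then $\int_{[-1,1]^3}|\phi|\le C|\phi(z^0)|$, with an absolute constant $C$.
\end{lem}

\begin{proof}
It suffices to prove the statement in one variable and to apply it to each variable in turn. On the disc of radius $3$, the Riesz formula writes $-\phi$ as a positive harmonic function plus the Green potential of a positive measure. Harnack's inequality handles the harmonic part. For the potential, we need
\[
\int_{-1}^1\mathcal G(x,w)\,dx\le C\,\mathcal G(z^0,w),
\]
where $\mathcal G$ is the Green function. If $|w|\le2$, the left-hand side is bounded above and the right-hand side is bounded below. If $|w|>2$, the estimate follows from Harnack's inequality in the disc of radius $2$.
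\end{proof}

The next lemma records the two-constants theorem and Cartan's minimum modulus estimate; see \cite{Le}.

\begin{lem}\label{l:one}
There are absolute constants $c\in(0,1)$ and $C$ with the following properties. Let $f$ be holomorphic for $|t|\le20$, with values in a Hilbert space, and let $|f|\le M$.
\begin{enumerate}
\item If $|f|\le\epsilon$ on $[-1,1]$, then $|f|\le M^{1-c}\epsilon^c$ for $|t|\le3$.
\item If $f$ is scalar, there is $\varrho\in[2,3]$ such that $|f|\ge M(|f(0)|/M)^C$ on the circle $|t|=\varrho$.
\end{enumerate}
\end{lem}

\end{document}
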